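# Optimal exponents for oblivious and non-oblivious Nash approximation schemes

Claude

*Autonomous unpublished manuscript*

Daskalakis and Papadimitriou [DP] prove two lower bounds for oblivious algorithms, and give a non-oblivious scheme for two-strategy anonymous games with boundedly many player types. We improve both lower bounds to their optimal order. We also determine the best exponent for the non-oblivious problem, assuming the exponential time hypothesis for PPAD. Under that hypothesis, anonymous games have no FPTAS.

## 1. Previous and new results

### Definitions

Payoffs lie in $[-1,1]$. In a two-strategy anonymous game with types, a player's payoff depends on her own strategy and on how many other players of each type play 1. Let $p_i$ be her probability of playing 1. Her *advantage* $f_i$ is her expected payoff from 1 minus that from 0. A profile is

- *$\epsilon$-approximate* if $(1-p_i)f_i\le\epsilon$ and $-p_if_i\le\epsilon$ for all $i$;
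- *$\epsilon$-well-supported* if $p_i<1$ implies $f_i\le\epsilon$, and $p_i>0$ implies $f_i\ge-\epsilon$.

Our lower bounds hold even for approximate equilibria. Our algorithms find well-supported ones.

As in [DP], an *oblivious* algorithm samples candidates from a distribution independent of the payoffs. For bimatrix games, a candidate is a pair of mixed strategies. For anonymous games, it is a multiset of probabilities for each type, and it succeeds if some assignment to the players is an $\epsilon$-equilibrium. Running times suppress polynomial factors in the bit length of the payoffs.

### Best previous results

The literature is cited from memory, and novelty is claimed relative to the following results.

**Bimatrix games.** Oblivious algorithms need $\Omega(n^{(0.8-34\epsilon)\log_2n})$ samples [DP, Theorem 4], and $n^{O(\log n/\epsilon^2)}$ suffice (Lipton–Markakis–Mehta, EC 2003). Rubinstein (FOCS 2016) proved a conditional bound $n^{\log^{1-o(1)}n}$ for all algorithms at a small constant $\epsilon$. Neither lower bound has the factor $\epsilon^{-2}$.

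**Anonymous games, oblivious algorithms.** The lower bound is $2^{\Omega(\epsilon^{-1/3})}$, with three types [DP, Theorem 5]. The upper bound is $\mathrm{poly}(n)(1/\epsilon)^{O(\epsilon^{-2})}$ (Daskalakis, WINE 2008).

**Anonymous games, all algorithms.**

- [DP, Theorem 8] gives time $\mathrm{poly}(n)(1/\epsilon)^{O(\log^2(1/\epsilon))}$.
- Diakonikolas–Kane–Stewart [DKS] and Daskalakis–De–Kamath–Tzamos (both STOC 2016) obtain quasi-polynomial dependence on $1/\epsilon$ for any fixed number of strategies. For two strategies, the method of [DKS] gives exponent $O(\log(1/\epsilon))$.
- Cheng–Diakonikolas–Stewart (SODA 2017) reach $\epsilon=n^{-1+c}$ in polynomial time, for every fixed $c>0$.
- Chen–Durfee–Orfanou (STOC 2015) prove PPAD-hardness for seven strategies and exponentially small $\epsilon$.

These works leave the existence of an FPTAS open.

### New results

**Theorem A.** There is $\epsilon_0>0$ such that, for $n^{-1/3}\le\epsilon\le\epsilon_0$, every oblivious algorithm has success probability $n^{-\Omega(\log n/\epsilon^2)}$ on some $n\times n$ zero-sum game. Thus Lipton–Markakis–Mehta is optimal among oblivious algorithms in both parameters.

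**Theorem B.** For two-strategy anonymous games, the optimal dependence of an oblivious scheme on $\epsilon$ is $2^{\Theta(\epsilon^{-2/3})}$.

1. With one type and $n=\lfloor(4000\epsilon)^{-2/3}\rfloor$ players, every oblivious algorithm has success probability $2^{-\Omega(\epsilon^{-2/3})}$ on some game.
2. For any fixed number of types, a deterministic oblivious algorithm runs in time $\mathrm{poly}(n)\,2^{O(\epsilon^{-2/3})}$.

The *exponential time hypothesis (ETH) for PPAD* (Babichenko–Papadimitriou–Rubinstein, ITCS 2016) says that End-of-Line with circuits of size $s$ needs time $2^{\tilde\Omega(s)}$.

**Theorem C.** Consider two-strategy anonymous games.

1. For any fixed number of types, time $\mathrm{poly}(n)(1/\epsilon)^{O(\log(1/\epsilon))}$ suffices.
2. Under ETH for PPAD, time $\mathrm{poly}(n)(1/\epsilon)^{O(\log^{1-c}(1/\epsilon))}$ is impossible for every $c>0$, already with two types.
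3. With two types and $\epsilon$ written in binary, the problem is PPAD-hard.

Parts 2 and 3 also hold for ordinary, one-type anonymous games with three strategies.

Part C1 adapts the method of [DKS] to types. I include it to establish tightness and do not claim it as new. The non-oblivious complexity with two strategies and only one type is not settled here.

Notation is local to each section.

## 2. Proof of Theorem A

As in [DP], we hide a small game in a random set of rows. Using random matrices to force large supports goes back to Althöfer and to Klein–Young. The block estimate below follows an idea of Montgomery-Smith.

Set
$$b=\lfloor(\ln n)/20\rfloor,\quad h=\lfloor(200\epsilon)^{-2}\rfloor,\quad \tau=h^{-1/2},\quad m=bh,\quad k=10^6m.$$
For small $\epsilon_0$, the number $n$ is large and $k\le n^{3/4}$.

There exist $n$ vectors in $\{\pm1\}^k$ such that:

- each has coordinate average at least $-\tau/100$;
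- every closed halfspace containing at least a $\rho=\frac12n^{-1/8}$ fraction of the cube contains one of them.

Indeed, random vectors have the first property with probability at least $1-1/n$, by Hoeffding's inequality. The $\epsilon$-net theorem (Haussler–Welzl; Blumer et al.) says that $O((k/\rho)\log(1/\rho))\le n$ samples have the second with probability at least $1/2$.

Use these vectors as columns on a uniformly random set $S$ of $k$ rows. All other rows pay $-1$ to the row player. This zero-sum game has value at least $-\tau/100$. The row strategy $x$ of an $\epsilon$-approximate equilibrium guarantees the value minus $2\epsilon$. Hence every column $\sigma$ satisfies
$$\langle x_S,\sigma\rangle-x(S^c)\ge-\tau/50. \tag{1}$$
Some column has $\langle x_S,\sigma\rangle\le0$, so $x(S^c)\le\tau/50$.

Take $T\subseteq S$ of size $m$ and split it into $b$ blocks of size $h$. For uniform signs $\sigma$, Paley–Zygmund and symmetry show that each block $B$ satisfies
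$$\langle x_B,\sigma_B\rangle\le-\tfrac12\|x_B\|_2\le-\tfrac\tau2x(B)$$
with probability at least $3/32$. The coordinates in $S\setminus T$ contribute at most zero with probability at least $1/2$. Since $\frac12(3/32)^b\ge\rho$, some column has $\langle x_S,\sigma\rangle\le-\tau x(T)/2$. By (1), $x(T)\le1/25$.

Let $U$ index the $m$ largest coordinates of $x$, with ties broken by index. Then $x(S\setminus U)\ge1/2$, so every coordinate in $U$ is at least $1/(2k)$. For small $\epsilon_0$, it follows that $|U\setminus S|\le k\tau/25\le m/2$.

The set $U$ depends only on $x$. A fixed candidate therefore succeeds with probability at most
$$\Pr_S[|U\cap S|\ge m/2]\le2^m(k/n)^{m/2}=n^{-\Omega(\log n/\epsilon^2)}.$$
Averaging over the algorithm's distribution finishes the proof. ∎

## 3. Proof of Theorem B1

We may assume that $n$ is large. Put $s=1/(10\sqrt n)$, so that $\epsilon\le s/(400n)$. Let $g(x)$ be $s(x-n/2)$ clipped to $[-1,1]$. Writing $x$ for the number of other players who play 1, define:

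- $\lfloor n/4\rfloor$ *followers*, who get $g(x)$ from strategy 1 and $\theta_i$ from strategy 0;
- the remaining *contrarians*, who get $-g(x)$ from strategy 1 and zero from strategy 0.

The $\theta_i$ are independent and uniform in $[-3s,3s]$.

Fix a multiset $\{p_1,\dots,p_n\}$ that succeeds for some $\theta$. Let $N$ be the corresponding sum of independent indicators, and let $N_{-j}$ omit the $j$th. Put $G=\mathbb Eg(N)$ and
$$v_j=\mathbb Eg(N_{-j})=G-p_js_j,\qquad s_j=\mathbb E[g(N_{-j}+1)-g(N_{-j})]\in[0,s].$$
These numbers depend only on the multiset. Also, $|G-g(\mathbb EN)|\le s\sqrt n/2=1/20$.

If $G>2s$, every contrarian has probability at most $\epsilon/s\le0.01$. Then $\mathbb EN\le0.26n$ and $g(\mathbb EN)=-1$, a contradiction. Likewise, $G<-2s$ would give $\mathbb EN\ge0.74n$ and $g(\mathbb EN)=1$.

Thus $|G|\le2s$, which implies $|\mathbb EN-n/2|\le\sqrt n$. Chebyshev's inequality now gives $s_j\ge s/2$ for all $j$.

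Let $I=[G-0.3s,G-0.2s]\subseteq[-3s,3s]$. Suppose a follower with $\theta_i\in I$ is assigned $p_j$. Her advantage $v_j-\theta_i$ is at least $0.1s$ if $p_j\le0.1$, and at most $-0.15s$ if $p_j\ge0.9$. Both cases violate equilibrium. So $0.1<p_j<0.9$, and therefore $|v_j-\theta_i|\le10\epsilon$.

Consequently, every $\theta_i$ must avoid the fixed set
$$I\setminus\bigcup_j[v_j-10\epsilon,v_j+10\epsilon].$$
Its length is at least $0.1s-20n\epsilon\ge0.05s$. The multiset thus succeeds with probability at most $(119/120)^{\lfloor n/4\rfloor}$. Average over the algorithm's distribution. ∎

## 4. The algorithms

For a list $p$ of probabilities, let $P_p(z)=\prod_i(1-p_i+p_iz)$. Let $\|\cdot\|$ be the sum of the absolute values of a polynomial's coefficients. This norm is submultiplicative. We use two known facts.

**Rounding** (Daskalakis, WINE 2008; the probabilistic form of [DP, Theorem 6]). For every $p\in[0,1]^n$ and positive integer $k$, there is a list $q$ that agrees with $p$ wherever $p_i\in\{0,1\}$ and satisfies
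$$\|P_p-P_q\|=O(1/k),\qquad \|P_{p_{-i}}-P_{q_{-i}}\|=O(1/k)\quad\text{for all }i. \tag{2}$$
Moreover, $q$ has one of two forms:

- *sparse*: at most $k^3$ entries lie in $(0,1)$, and all are multiples of $k^{-2}$;
- *binomial*: all entries in $(0,1)$ equal one multiple of $1/(kn)$.

**Smoothness.** A sum of independent indicators with variance $v$ is unimodal and has largest atom $O((1+v)^{-1/2})$. Hence
$$\|(z-1)P_p\|=O((1+v)^{-1/2}). \tag{3}$$

Take $k=\lceil C/\epsilon\rceil$, with $C$ large in terms of the number of types. Rounding each type of an exact equilibrium gives an $O(1/k)$-well-supported equilibrium in which every type is sparse or binomial. There are only $\mathrm{poly}(n,k)$ binomial multisets.

### Signatures

Let $D=\lceil C'\log k\rceil$ for a large constant $C'$. Divide the mixed entries of a sparse list into the classes $(0,\frac14)$, $[\frac14,\frac34]$ and $(\frac34,1)$, with centres $c=0,\frac12,1$. The list's *signature* records:

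- the numbers of zeros, ones and members of each class;
- for each class and $1\le r\le D$, the sum of $\lfloor4^D(p_i-c)^r\rfloor$ over that class;
- the multiset of middle-class values, if there are at most $D$ of them.

There are $\mathrm{poly}(n)2^{O(\log^2k)}$ signatures. The signature after appending a value depends only on that value and the old signature. Dynamic programming therefore finds a representative of every realizable signature in time $\mathrm{poly}(n)2^{O(\log^2k)}$.

**Lemma 1.** Sparse lists $p,q$ with equal signatures satisfy $\|P_p-P_q\|\le1/k$. This remains true after deleting one common value from both.

*Proof.* In either situation, the recorded counts and sums agree, and the middle classes are identical or have at least $D$ members. Fix $|z|=1$ and a class with centre $c$.

Unless $c=\frac12$ and $\operatorname{Re}z<0$, write
$$1-p_i+p_iz=(1-c+cz)(1+(p_i-c)\omega),\qquad \omega=\frac{z-1}{1-c+cz}.$$
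Here $|\omega|\le2$ and $|p_i-c|\le1/4$. By the power series for the logarithm, the sums of $\log(1+(p_i-c)\omega)$ for the two lists differ by at most
$$\sum_{r\le D}2^rk^34^{-D}+2k^32^{-D}=O(k^32^{-D}).$$
The two class products have modulus at most one, so they also differ by $O(k^32^{-D})$.

In the excluded case, the class products are equal or both have modulus at most $(5/8)^{D/2}$.

Finally, $P_p-P_q$ has at most $k^3+1$ nonzero coefficients, each bounded by its maximum modulus on the unit circle. A large $C'$ gives the claim. ∎

### Proof of Theorem C1

We run the search of [DP] with these signatures. Guess a signature for each type. For a binomial type, guess the multiset itself and use the counts of its three values as the signature.

For each player $i$ and possible value $a$, look for a representative that has her type's guessed signature once $a$ is appended. If one exists, use it and the other types' representatives to estimate $f_i$. Allow $a$ if this estimate satisfies the $\epsilon/2$-well-supported condition.

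By Lemma 1, the estimate is within $O(1/k)$ of $f_i$ in every profile with the guessed signatures and $p_i=a$. So every allowed profile with these signatures is $\epsilon$-well-supported. For the correct guess, the rounded equilibrium is allowed. Dynamic programming over the players, with partial signatures as states, finds an allowed profile whenever one exists. ∎

### Proof of Theorem B2

For a sparse list, let $V=\sum_i\min(p_i,1-p_i)$. Its variance lies between $V/2$ and $V$. Let $\sigma\ge1$ be the least power of two with $\sigma^2\ge V$. Refine the signature by also recording:

- the number $V$;
- the histogram of $\lfloor(k/\sigma)\min(p_i,1-p_i)\rfloor$, separately for entries in $(0,\frac12]$ and in $(\frac12,1)$;
- all middle-class values, if $\sigma\le k^{1/4}$.

**Counting.** The last item has $k^{O(\sqrt k)}$ possibilities. Apart from its zero bin, each histogram is a partition of an integer at most $\sigma k$ into parts at most $B=k/\sigma$.

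If $\sigma\le k^{1/3}$, the standard bound on the partition function gives $e^{O(\sqrt{\sigma k})}\le e^{O(k^{2/3})}$ possibilities.

Otherwise, put $a=\sigma/k^{1/3}>1$. Evaluating the partition generating function at $e^{-1/\sigma^2}$ bounds the count by
$$e^B\prod_{1\le j\le B}(1-e^{-j/\sigma^2})^{-1}
\le e^B\prod_{1\le j\le B}\Big(1+\frac{\sigma^2}j\Big)
\le\Big(e^2\Big(1+\frac{\sigma^2}B\Big)\Big)^B.$$
The logarithm of this bound is $k^{2/3}(2+\ln(1+a^3))/a=O(k^{2/3})$.

So there are $\mathrm{poly}(n)2^{O(k^{2/3})}$ refined signatures. For fixed $\sigma$, the same count applies to partial lists. Dynamic programming constructs a representative of each within the claimed time, without looking at the payoffs.

**Accuracy.** Let $p,q$ have the same refined signature. Order $q$ so that the pure entries agree, the entries recorded in the last item agree, and all other matched entries share a bin. Then $|p_i-q_i|\le\sigma/k$. We prove (2), whose first half is Lemma 1.

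Fix $i$, and put $R=P_{p_{-i}}$, $R'=P_{q_{-i}}$ and $\Delta=z-1$. Then
$$E:=(1+p_i\Delta)(R-R')=P_p-P_q+(q_i-p_i)\Delta R'.$$
By (3), $\|\Delta R'\|=O(1/\sigma)$, so $\|E\|=O(1/k)$. There are three cases.

- If $p_i=q_i$, apply Lemma 1.
- If $p_i\notin[\frac14,\frac34]$, then $\|E\|\ge|1-2p_i|\,\|R-R'\|\ge\frac12\|R-R'\|$.
- Otherwise, $\sigma>k^{1/4}$. Split the factors of $R$ into four groups, each of variance $\Omega(\sigma^2)$. By (3), $\|\Delta^4R\|=O(\sigma^{-4})=O(1/k)$, and likewise for $R'$. The identity
$$R-R'=\sum_{j=0}^3(-p_i\Delta)^jE+p_i^4\Delta^4(R-R')$$
then gives $\|R-R'\|=O(1/k)$.

Thus replacing each sparse type of the rounded equilibrium by its representative leaves an $\epsilon$-well-supported equilibrium.

The algorithm enumerates, for each type, all representatives and all binomial multisets. Given the multisets, a player's advantage depends only on the value assigned to her. Each candidate can therefore be tested by bipartite matching. ∎

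## 5. From End-of-Line to a few real equations

An End-of-Line instance consists of circuits $S,P$ on bit strings, of total size $s$. There is an edge $v\to v'$ when $v\ne v'$, $S(v)=v'$ and $P(v')=v$. Write $e^+(v),e^-(v)\in\{0,1\}$ for the out-degree and in-degree. Given that $e^+(0)=1$ and $e^-(0)=0$, the task is to find $v\ne0$ with $e^+(v)\ne e^-(v)$.

A *$(d,\delta)$-system* consists of $d$ index triples $I_k$ and $d$ functions $F_k:\mathbb R^3\to[\frac13,\frac23]$. Each function is $1/\delta$-Lipschitz and computable to $j$ bits in time $\mathrm{poly}(d,1/\delta,j)$. A *solution* is a vector $u\in\mathbb R^d$ with
$$|u_k-F_k(u_{I_k})|\le\delta\quad\text{for all }k.$$

**Lemma 2.** End-of-Line reduces in time $\mathrm{poly}(s/\delta)$ to solving a $(d,\delta)$-system, with either choice of parameters:

- (i) $d$ and $\log(1/\delta)$ are $O(\sqrt s\log^3s)$;
- (ii) $d$ and $1/\delta$ are $\mathrm{poly}(s)$.

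Storing computations in labels and using blocks of $\sqrt s$ bits are ideas from Rubinstein's work. Step 3 is a variant of the path embeddings of Hirsch–Papadimitriou–Vavasis and Rubinstein.

From now on, $\operatorname{cl}$ denotes clipping to $[0,1]$.

*Proof.* **Step 1: make the circuits shallow.** Take a circuit with $q=O(s)$ gates, in topological order, that computes $S,P,e^+,e^-$. Let $\tau_j(v)$ list the input $v$ and the values of the first $j$ gates, leaving the others blank. Replace each edge $v\to v'$ by the path
$$\begin{aligned}(\tau_q(v),\varnothing)&\to(\tau_q(v),\tau_0(v'))\to\cdots\to(\tau_q(v),\tau_q(v'))\\
&\to(\tau_{q-1}(v),\tau_q(v'))\to\cdots\to(\tau_0(v),\tau_q(v'))\to(\tau_q(v'),\varnothing).\end{aligned}$$
All other labels are isolated. Endpoints of the new graph correspond to endpoints of the old one.

A partial transcript can be verified by checking all gates in parallel. Each displayed label contains a full transcript, which certifies the relevant edge. A step in either direction fills one gate, erases one gate, or copies and clears fields.

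So the new $S,P,e^\pm$ have circuits of size $O(s)$ and depth $O(\log s)$. XOR all labels with the source label to make the source zero again.

**Step 2: pack bits into words.** For (i), introduce copy gates so that every wire has one consumer. The size stays $O(s)$ and the depth is $O(\log^2s)$. Store the wires in $b$ words of $b$ bits, where $b=\Theta(\sqrt s)$ is a sufficiently large power of two.

To execute a layer, permute the bits so that the wires of each gate lie in one word, then apply one lookup table to each word. A Beneš network performs any fixed permutation in $O(\log s)$ rounds. Each round swaps some pairs of bits whose addresses differ in one fixed position, so each new word depends on at most two old words.

Put $M=2^b$. Vertices are now elements of $\mathcal V=\{0,\dots,M-1\}^m$ with $m\le b$. The functions $S,P,e^\pm$ are computed by $O(b\log^3s)$ two-input tables, in depth $O(\log^3s)$.

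For (ii), keep the Boolean circuits of Step 1, with $M=2$ and $m=O(s)$.

In both cases, extend each table to $[0,M-1]^2$ by bilinear interpolation. The extended $e^\pm$ take values in $[0,1]$.

**Step 3: define a continuous map.** Its arguments are $y=(x,x')\in\mathbb R^{2m}$ and a "clock" $c=c_1+ic_2\in\mathbb C$. In this proof, $\|\cdot\|$ and distances to $\mathcal V$ use the maximum norm.

Let $r:\mathbb R\to[0,M-1]$ be piecewise linear, 2-Lipschitz, and equal to $j$ on $[j-\frac14,j+\frac14]$ for $j=0,\dots,M-1$. Applying $r$ coordinatewise, put
$$v=r(x),\quad v'=r(x'),\quad h=\operatorname{cl}(4c_2-2),\quad \lambda=\operatorname{cl}(2c_1+\tfrac12).$$
Define
$$\begin{aligned}
T^+&=(v,\ v+h(S(v)-v)),& w^+&=e^+(v)\operatorname{cl}\big(1-4\max\{\operatorname{dist}(x,\mathcal V),\|y-T^+\|\}\big),\\
T^-&=(v'+h(P(v')-v'),\ v'),& w^-&=e^-(v')\operatorname{cl}\big(1-4\max\{\operatorname{dist}(x',\mathcal V),\|y-T^-\|\}\big),
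\end{aligned}$$
$$\sigma=2\big(\lambda w^++(1-\lambda)w^-\big)-1,\qquad G=\frac{(1+i\sigma)c}{\max(|c|,1/4)}.$$
The map is
$$y\mapsto\operatorname{cl}(4|c|-1)\big(\lambda T^++(1-\lambda)T^-\big),\qquad c_1\mapsto\operatorname{Re}G,\qquad c_2\mapsto\max\{\operatorname{Im}G,\tfrac13-10\|y\|\}.$$
Informally, one turn of the clock carries $(v,v)$ through $(v,S(v))$ to $(S(v),S(v))$. The clock runs forward on these paths and backward away from them.

Consider a point whose coordinates each move by at most $\theta=10^{-3}$. We show that it yields an endpoint other than zero. The definitions give two facts.

- **(a)** If $w^+>0$, then $v\in\mathcal V$, $e^+(v)=1$ and $\|y-T^+\|<1/4$. Conversely, if $v\in\mathcal V$, $e^+(v)=1$ and $\|y-T^+\|\le\theta$, then $w^+\ge1-4\theta$. The analogous statements hold for $w^-$.
- **(b)** If $\|y\|\le\theta$, then $c_2\ge\frac13-11\theta>\frac14$.

Suppose first that $\frac13-10\|y\|>\operatorname{Im}G$. Since $|G|\le\sqrt2$, we have $\|y\|<1/4$. Also $c_2\le\frac13+\theta$. Hence $h=0$ and $T^\pm=0$, so $\|y\|\le\theta$.

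It follows that $c_2>1/4$, $w^-=0$ and $|\sigma-(2\lambda-1)|\le8\theta$. The number $(2\lambda-1)c_1$ is nonnegative, and equals $|c_1|$ when $|c_1|\ge1/4$. Therefore
$$\operatorname{Im}G=\frac{c_2+\sigma c_1}{|c|}\ge\frac{\max(c_2,|c_1|)}{|c|}-8\theta>\frac13,$$
a contradiction.

Thus $|G-c|\le2\theta$. If $|c|\le1/4$, then $\|y\|\le\theta$, contradicting (b). So $\big|1+i\sigma-|c|\big|\le2\theta$, which gives
$$|c|\ge1-2\theta,\qquad |\lambda w^++(1-\lambda)w^--\tfrac12|\le\theta,\qquad \|y-\lambda T^+-(1-\lambda)T^-\|\le\theta. \tag{4}$$
By (a), this is impossible when $\lambda\in\{0,1\}$. Hence $|c_1|<1/4$ and $|c_2|>3/4$. By (4), at least one of $w^\pm$ is positive.

If $c_2>3/4$, then $h=1$. By (a), $v\to v'$ is an edge and $T^+=T^-=(v,v')$. Both weights are then at least $1-4\theta$, contradicting (4).

So $c_2<-3/4$ and $h=0$. Now (a) gives $v=v'\in\mathcal V$, and (4) gives $\|y-(v,v)\|\le\theta$. At least one of $e^\pm(v)$ equals 1. If both did, both weights would again contradict (4). Thus $v$ is an endpoint, and $v\ne0$ by (b).

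**Step 4: write the equations.** The map takes values in the box $[0,M-1]^{2m}\times[-2,2]^2$. Besides the tables, it uses $O(m)$ gates of fan-in at most three, in additional depth $O(\log m)$.

For inputs within distance one of the box, all intermediate values lie in $[-K,K]$ for some $K=M^{O(1)}$. Clip the arguments and output of each gate to this interval. All gates are then $M^{O(1)}$-Lipschitz.

Introduce a variable and an equation for each gate. For each input, introduce a variable equated to the corresponding output, clipped to the box. By induction on depth, errors in these equations are amplified by at most $M^{O(\mathrm{depth})}$.

Rescale $[-K,K]$ to $[\frac13,\frac23]$ and take $\delta=M^{-C\cdot\mathrm{depth}}$ for a large constant $C$. Every solution then gives a point moved by at most $\theta$. The parameters are as claimed. ∎

## 6. From equations to an anonymous game

**Lemma 3.** Solving a $(d,\delta)$-system, with $d\ge2$ and $\delta\le1/2$, reduces in time $\mathrm{poly}(d/\delta)$ to finding an $\epsilon$-approximate equilibrium of a game with two strategies and two types. Here $n\le\mathrm{poly}(d/\delta)$ and
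$$n\le1/\epsilon\le(d^d/\delta)^{O(1)}.$$

Type $Y$ consists of *workers* and *controllers*, and the unknowns $u_k$ will be statistics of this type. Type $X$ consists of *registers*, which report those statistics to the workers.

Fixing a type's total so that a player can infer her own probability is an idea from [DP, Appendix B]. The main new point is that only $\mathrm{poly}(d)$ workers are appreciably active at once, however fine the resolution $\delta$. This is why the required precision involves $\delta^{O(1)}$ rather than $\delta^{O(d)}$.

### 6.1 Test polynomials

Let $a_1,\dots,a_d$ be the Chebyshev nodes of $[0,1]$, with Lagrange basis $\ell_1,\dots,\ell_d$. We use the standard bounds $|\ell_k|\le2$ on $[0,1]$ and $a_k,1-a_k\ge1/(4d^2)$. Define
$$\psi_k(a)=\ell_k(a)\frac{a(1-a)^3}{a_k(1-a_k)^3},\qquad \phi_k(a)=\pi^{-2}\big(a^2\psi_k(a)\big)''.$$
The polynomial $\phi_k$ has degree $D=d+3$ and vanishes at 0 and 1. By Markov's inequality for derivatives of polynomials, $|\phi_k|,|\phi_k'|\le\Phi$ on $[0,1]$, for some $1\le\Phi\le d^{O(1)}$.

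Let $\beta(z)=(1-|z|^2)_+$ on Euclidean $\mathbb R^4$. For $j\ge1$, we have $\int\beta^j=\pi^2/((j+1)(j+2))$. Comparing monomials gives
$$\int_{\mathbb R^4}\phi_k(a_l\beta(z))\,dz=\psi_k(a_l)=\mathbf 1_{k=l}. \tag{5}$$

### 6.2 Workers

Write $u^{(l)}=(u_{I_l},u_l)\in\mathbb R^4$. Fix a piecewise linear cutoff $\chi:\mathbb R^4\to[0,1]$ that is 1 on $[-1,2]^4$ and 0 outside $[-2,3]^4$. Put
$$\rho_l(\xi)=\chi(\xi)\operatorname{cl}\Big(\frac12+\frac{F_l(\xi_1,\xi_2,\xi_3)-\xi_4}{\delta}\Big).$$
It suffices to force
$$|u_k-\rho_k(u^{(k)})|\le0.3\quad\text{for all }k. \tag{6}$$
Indeed, (6) places $u$ in $[-1,2]^d$, where the cutoffs equal 1. If $u_k>F_k(u_{I_k})+\delta/2$, then $\rho_k=0$ but $u_k>1/3$, contradicting (6). The opposite deviation is symmetric. So (6) solves the system with error $\delta/2$.

Let $H=\lceil Cd\Phi\rceil$ for a large constant $C$. Choose $r=\Theta(\delta^2/H)$ so that each $\rho_l$ changes by at most $1/H$ over distance $r$.

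For each $l$ and each grid point $\xi\in(r/H)\mathbb Z^4\cap[-2,3]^4$, create $n_l(\xi)$ workers. Here $n_l(\xi)\in\{0,\dots,H\}$ is any integer within 1 of $H\rho_l(\xi)$. There are $\mathrm{poly}(d/\delta)$ workers. Associate with each such worker $i$ the function
$$b_i(u)=a_l\big(1-|u^{(l)}-\xi|^2/r^2\big)<1.$$

For every $u\in\mathbb R^d$, at most $W=dH(2H+1)^4$ workers have $b_i(u)>0$. Moreover,
$$\Big|H^{-5}\sum_i\phi_k(b_i(u)_+)-\rho_k(u^{(k)})\Big|\le0.1. \tag{7}$$

To prove (7), fix $l$. The function $\phi_k(a_l\beta(z))$ is supported in the unit ball, bounded by $\Phi$, and $2\Phi$-Lipschitz. The points $z=(u^{(l)}-\xi)/r$ form a grid of spacing $1/H$. Within the unit ball, $n_l(\xi)/H$ is within $2/H$ of $\rho_l(u^{(l)})$, where we set $n_l=0$ outside $[-2,3]^4$.

By Riemann summation and (5), the workers with index $l$ contribute $\rho_l(u^{(l)})\mathbf 1_{k=l}+O(\Phi/H)$. Summing over $l$ gives (7).

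Set $R=2(D+1)+2d$ and $W_0=W+3R+10$. Type $Y$ consists of the workers and $2W_0$ controllers. Note that $W_0=d^{O(1)}$.

### 6.3 The statistics

Let $N$ be the number of type-$Y$ players playing 1. For an integer $T=d^{O(1)}$ chosen below, put $\bar N=\min(N,T)$. For $1\le j\le D$, define
$$w_j=\frac j{DT},\qquad A_j=\mathbb E(1+w_j)^{\bar N},\qquad B_j=\mathbb E\big[\bar N(1+w_j)^{\bar N-1}\big],\qquad m_j=B_j/A_j.$$
In every profile, $1\le A_j\le3$ and $0\le m_j\le T$. Also set $A_0=1$ and $B_0=m_0=\mathbb EN$.

Since $\phi_k(p)/p$ has degree $D-1$, partial fractions give
$$\frac{\phi_k(p)}{\prod_{j=1}^D(1+w_jp)}=\sum_{j=1}^Dc_{kj}\frac p{1+w_jp},\qquad c_{kj}=\frac{-w_j\phi_k(-1/w_j)}{\prod_{l\ne j}(1-l/j)}.$$
In particular, $|c_{kj}|\le(DT)^{O(D)}$. For any profile, **define**
$$u_k=H^{-5}\sum_{j=1}^Dc_{kj}m_j.$$

We can choose $T$ so that
$$m_0\le3W_0\quad\Longrightarrow\quad\Big|u_k-H^{-5}\sum_{i\in Y}\phi_k(p_i)\Big|\le0.1. \tag{8}$$
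To see this, note that without truncation, $B_j/A_j$ would equal $\sum_{i\in Y}p_i/(1+w_jp_i)$. Truncation changes $A_j$ and $B_j$ by at most
$$\mathbb E[4^N\mathbf 1_{N>T}]\le2^{-T}\mathbb E8^N\le2^{-T}e^{21W_0}.$$
It changes their ratio by at most $T+1$ times this amount.

Removing the denominator $\prod_j(1+w_jp_i)$ changes the $i$th term by at most $\Phi p_iD/T$. The error in (8) is therefore at most
$$(DT)^{O(D)}2^{-T}e^{21W_0}+3W_0\Phi D/T.$$
This is below $0.1$ when $T$ is a sufficiently large fixed power of $d$.

### 6.4 Registers and payoffs

Write $O_*(x)$ for a quantity of absolute value at most $(d^d/\delta)^{O(1)}x$. We use a parameter $\eta=(\delta d^{-d})^{C_1}$ and put $\gamma=\eta^{12}$. The constants in $O_*$ never depend on $C_1$, which is chosen last and sufficiently large.

Type $X$ consists of $R$ registers:

- a first layer $(j,\pm)$, for $0\le j\le D$;
- a second layer $[k,\pm]$, for $1\le k\le d$.

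Give each register $x$ a *home* $\nu_x\in[\frac14,\frac34]$. Registers $[k,+]$ and $[k,-]$ share a home. Otherwise, homes are at least $1/(2R)$ apart. Write
$$\zeta_x=p_x-\nu_x,\qquad \mu=\sum_{x\in X}\zeta_x,\qquad \lambda=W_0-m_0.$$

For a player $i$, let $J=X\setminus\{i\}$, and let $N_J$ count the members of $J$ playing 1. For a home $\nu$, define
$$Q_i(\nu)=\frac{\prod_{x\in J}(p_x-\nu)}{\prod_{x\in J:\nu_x\ne\nu}(\nu_x-\nu)}.$$
The numerator equals $\mathbb E[(1-\nu)^{N_J}(-\nu)^{|J|-N_J}]$. Thus $Q_i(\nu)$ is the expectation of a function of $N_J$ bounded by $(2R)^R=O_*(1)$. If all $\zeta_x=O_*(\eta)$, then
$$Q_i(\nu)=(1+O_*(\eta))\prod_{x\in J:\nu_x=\nu}\zeta_x. \tag{9}$$

Define player $i$'s *readings* by
$$\tilde m_j=\eta^{-1}Q_i(\nu_{(j,+)}),\qquad \tilde u_k=H^{-5}\sum_{j=1}^Dc_{kj}\tilde m_j,\qquad \tilde v_k=-\eta^{-6}Q_i(\nu_{[k,+]}).$$
Workers use all three readings. Second-layer registers use only the first two. For a worker, let $\tilde b_i$ be obtained by expanding $b_i$ and replacing each $u_k^2$ by $\tilde v_k$ and each linear term $u_k$ by $\tilde u_k$.

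Give the registers the targets
$$t_{(j,\pm)}=\pm\eta m_j,\qquad t_{[k,\pm]}=\pm\eta^3\tilde u_k,$$
where each second-layer register uses its own reading. Let $A_x=A_j$ for $x=(j,\pm)$, and $A_x=1$ in the second layer. The advantages are
$$\begin{array}{ll}
\text{register }x:&f_x=A_x(\mu-\zeta_x+t_x)+\lambda,\\[2pt]
\text{controller }j\in\{1,\dots,2W_0\}:&f_j=\mu-3j\gamma,\\[2pt]
\text{worker }i:&f_i=\tilde b_i-\tilde m_0+(m_0-p_i)+\eta^{-11}\mu.
\end{array}$$

Each is the expectation of a function of the two counts of *other* players. Indeed:

- $\mu-\zeta_x$ is the expected count of the other registers, minus a constant;
- its product with $A_x$ is an expectation, because the two types randomize independently;
- in the first layer, $A_xt_x=\pm\eta B_j$;
- $m_0-p_i$ is the expected count of the other type-$Y$ players.

Pay that function for strategy 1, and zero for strategy 0. All payoffs have absolute value at most $\eta^{-12}$. We normalize them in Section 6.6.

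### 6.5 Every $\gamma$-well-supported equilibrium satisfies (6)

If an advantage has the form $A(b-p)$, where $A\ge1$ and $p$ is the player's own probability, then the equilibrium condition gives $|p-\operatorname{cl}(b)|\le\gamma$. In particular,
$$\big|p_x-\operatorname{cl}(\nu_x+t_x+\mu+\lambda/A_x)\big|\le\gamma. \tag{10}$$
In every profile, $|\mu|\le R$ and $t_x=O_*(\eta)$. Also $\sum_xt_x=O_*(\eta^2)$, because the first-layer targets cancel. By (10),
$$|\lambda|\ge3R+9\quad\Longrightarrow\quad \mu\lambda>0, \tag{11}$$
since all registers are then within $\gamma$ of 1 if $\lambda>0$, and within $\gamma$ of 0 if $\lambda<0$.

**The register total is nearly fixed.** If $\mu>7W_0\gamma$, all controllers play 1. Then $\lambda\le-W_0$, contradicting (11).

If $\mu<-\eta^4$, all controllers play 0. So do all workers, because $\eta^{-11}\mu<-\eta^{-7}$ while their other terms are $O_*(\eta^{-6})$. Then $\lambda=W_0$, again contradicting (11). Hence
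$$-\eta^4\le\mu\le7W_0\gamma\le\eta^4. \tag{12}$$

**The readings are accurate.** If $|\lambda|\ge0.1$, then (10) makes all $\zeta_x$ have the same sign and magnitude at least $0.03$, contradicting (12). So $|\lambda|<0.1$, and no clipping occurs in (10). Summing (10) over the registers gives $\lambda=O_*(|\sum_xt_x|+\eta^4)$. Therefore
$$\zeta_x=t_x+O_*\Big(\Big|\sum_{x'}t_{x'}\Big|+\eta^4\Big). \tag{13}$$

In particular, $\zeta_x=t_x+O_*(\eta^2)$. By (9), every worker and second-layer register has
$$\tilde m_j=m_j+O_*(\eta),\qquad \tilde u_k=u_k+O_*(\eta).$$
This improves the bound on $\sum_xt_x$ to $O_*(\eta^4)$. A second use of (13) gives $\zeta_{[k,\pm]}=\pm\eta^3u_k+O_*(\eta^4)$. By (9), every worker has $\tilde v_k=u_k^2+O_*(\eta)$. Consequently,
$$f_i=b_i(u)-p_i+\eta^{-11}\mu+O_*(\eta). \tag{14}$$

**The workers behave as intended.** The bound $\mu\le7W_0\gamma$ and (14) give $p_i\le b_i(u)_++O_*(\eta)$. The workers' probabilities thus sum to at most $W+1$, and $m_0\le3W_0$.

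If $\mu<0$, the controllers all play 0. Then $\lambda\ge W_0-W-1=3R+9$, contradicting (11). Hence $0\le\mu\le7W_0\gamma$, and (14) yields
$$p_i=b_i(u)_++O_*(\eta)\quad\text{for every worker }i.$$

The controllers' thresholds are $3\gamma$ apart, so at most one controller mixes. Since $\phi_k(0)=\phi_k(1)=0$,
$$H^{-5}\Big|\sum_{i\in Y}\phi_k(p_i)-\sum_{\text{workers }i}\phi_k(b_i(u)_+)\Big|\le\Phi H^{-5}+O_*(\eta)\le0.1.$$
Together with (7) and (8), this proves (6).

### 6.6 Normalization

Multiply all payoffs by $\eta^{12}$, and round the strategy-1 payoffs to rationals in $[-1,1]$ with error at most $\eta^{24}/2$. Every $(\eta^{24}/2)$-well-supported equilibrium of this game satisfies (6).

Set $\epsilon=\eta^{50}$. Given an $\epsilon$-approximate equilibrium, remove each strategy of probability at most $\sqrt\epsilon$ and give its mass to the player's most likely strategy. Each surviving strategy was within $\sqrt\epsilon$ of optimal, and payoff differences change by $O(n\sqrt\epsilon)$. The resulting profile is $O(n\eta^{25})$-well-supported, which suffices.

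The tables have $\mathrm{poly}(d/\delta)$ entries, each of $O(d\log d+\log(1/\delta))$ bits, and can be computed in polynomial time. From the equilibrium we can compute $u$ to accuracy $\delta^2/8$ in polynomial time. This gives a solution of the system and proves Lemma 3. ∎

## 7. Proof of Theorem C2 and C3

Lemma 2(i) and Lemma 3 reduce End-of-Line of size $s$, in time $2^{\tilde O(\sqrt s)}$, to a two-type game with
$$n\le1/\epsilon\le2^{O(\sqrt s\log^4s)}.$$
We may assume $0<c\le1$. An algorithm with running time $\mathrm{poly}(n)(1/\epsilon)^{O(\log^{1-c}(1/\epsilon))}$ would solve End-of-Line in time $2^{\tilde O(s^{1-c/2})}$. This contradicts ETH for PPAD and proves C2.

Lemma 2(ii) and Lemma 3 give a polynomial-time reduction with $\log(1/\epsilon)=\mathrm{poly}(s)$. This proves C3.

For the last assertion, use one type and three strategies $0,1_X,1_Y$. A former type-$X$ player uses $1_X$ in place of 1 and receives $-1$ for playing $1_Y$. Treat former type-$Y$ players symmetrically. Divide the original payoffs by two, and set the remaining undefined table entries to zero.

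A forbidden strategy is worse than strategy 0 by 1, so it is unused in any well-supported equilibrium with error below 1. The counts of $1_X$ and $1_Y$ then reproduce the two-type game. The conversion from approximate to well-supported equilibria in Section 6.6 applies unchanged. Hence C2 and C3 hold for ordinary anonymous games with three strategies. ∎
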